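\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ball}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\gen}{\mathfrak g}
\newcommand{\hh}{\mathfrak h}

\begin{document}
\title{Hyperbolic energy and static ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be any metric on a closed orientable surface. We show that the infimum of the mass of three-dimensional conformally compact manifolds with scalar curvature at least $-6$, and with metric $h$ at infinity, is finite and is the mass of a complete static vacuum solution. This solution is conformally compact, apart from at most finitely many cylindrical ends of genus at least two. As applications, every static conformal infinity of spherical or toroidal topology is filled by a static soliton of least mass, and there exist static solitons without horizons whose conformal infinity is a hyperbolic surface of any genus at least two.
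\end{abstract}

\tableofcontents

\section{Introduction}

In~\cite{CDW} Chru\'sciel, Delay and Wutte used gluings at infinity to produce three-dimensional conformally compact, asymptotically locally hyperbolic manifolds with constant scalar curvature, higher-genus conformal infinity and negative mass. They went on to conjecture that, under the energy condition $R\ge -n(n-1)$, the mass is bounded from below by a constant determined by the geometry at infinity, and that the best such constant is the mass of a static metric. In other words, each conformal infinity should have a ground state. This is known for the round sphere, where the ground state is hyperbolic space~\cite{Wang,CH}, and for flat tori, where Brendle and Hung~\cite{BH} proved that it is the Horowitz-Myers metric~\cite{HM}. In both cases the answer was available in closed form before the inequality was proved. In higher genus it has not even been known whether a static solution without horizons exists, a problem posed by Galloway and Woolgar~\cite{GW}. The purpose of this paper is to construct ground states in space dimension three, for arbitrary geometry at infinity, by minimising the mass.

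Section~\ref{sMass} defines the infimum $m_0(h)$ of the mass, taken over conformally compact orientable three-manifolds of all topologies with $R\ge-6$ and with a given surface $(\Sigma,h)$ at infinity. In Section~\ref{sSpin} we show that $m_0(h)$ is finite. Witten's identity~\cite{Witten} diverges for a general $h$ (compare~\cite{ChengSkenderis}). We cancel the divergence by adding vector fields which are nonlinear in the spinor, and obtain a coercive estimate.

An arbitrary minimising sequence need not converge in any useful sense. In Section~\ref{sFlow} we use the Ricci flow with surgery to find one whose curvature is bounded in $L^2$. In time $t$ the flow changes the mass by $O(t)$, while it creates scalar curvature at a rate given by the square of the curvature. The excess scalar curvature can be traded for mass, so near the infimum that rate must be bounded.

The limit is taken in Section~\ref{sStatic}. This gives our first main result, Theorem~\ref{Tmain}: \emph{for every $(\Sigma,h)$ there is a complete static vacuum solution, with positive lapse and conformal infinity $-dt^2+h$, whose mass is $m_0(h)$.}

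In Section~\ref{sEnds} we show that any further end of this solution is a cylinder over a surface of genus at least two, and we give conditions which exclude such ends. This leads to the second main result, Corollaries~\ref{Csphere} and~\ref{Cgenus}: \emph{the ground state is a conformally compact static soliton on a handlebody for every metric on the sphere or the torus, and for every hyperbolic surface of genus $\gen$ with $\gen-1$ homologically independent, sufficiently short, closed geodesics.} The Horowitz-Myers metrics thus have counterparts in every genus. We do not prove uniqueness, and we do not decide whether cylindrical ends occur for the remaining metrics of higher genus; see Section~\ref{sOpen}.

The closest earlier existence results are those of Anderson, Chru\'sciel and Delay~\cite{ACD}. They fill static metrics of non-negative scalar curvature on $\R\times S^2$ by a continuity method, and obtain families of deformations of the Horowitz-Myers and Kottler solutions. That a minimiser of the mass must be static, if it exists, is known in several settings; see Huang and Jang~\cite{HJ}. The Ricci-harmonic flow near a given static solution is studied in~\cite{JKY}. For higher-genus infinity, Lee and Neves~\cite{LN} bound the supremum of the mass aspect function from below under topological conditions.

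Several ideas used below come from elsewhere. Lowering the mass by combining Ricci flow with conformal changes is due to Haslhofer~\cite{Haslhofer} in the asymptotically flat case, and the functional of Section~\ref{sFlow} is a relative of Perelman's $\lambda$~\cite{Perelman}. The use of $L^2$ curvature bounds in three-dimensional variational problems follows Anderson~\cite{Anderson}. Lemma~\ref{Linj} is a form of Witten's instability of a small circle~\cite{WittenKK}, and Lemma~\ref{Ldelay} is a static version of the theorems on time delay~\cite{GaoWald} and topological censorship~\cite{GSWW}.

\section{Hyperbolic mass}\label{sMass}

\subsection{The definition}

Throughout, $(\Sigma,h)$ is a closed connected oriented surface with a smooth metric of Gauss curvature $K$. On a collar $(0,x_0]\times\Sigma$ we set
\[
b=x^{-2}\big(dx^2+(1-\tfrac12Kx^2)h\big),\qquad V_0=x^{-1}+\tfrac14Kx .
\]
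These are the leading terms of the Fefferman-Graham expansion~\cite{FG} of a static vacuum metric $-V^2dt^2+g$ with conformal infinity $-dt^2+h$. Every static metric on $\R\times\Sigma$ is conformal to one of this last form. For constant $K$, the metric $b$ agrees up to $O(x^4)$ with the Birmingham-Kottler background of~\cite{CDW}. An estimate $O(x^a)$ refers to the $b$-norm and, unless stated otherwise, holds for all covariant derivatives as well.

For a metric $g$ we write
\[
S=R+6,\qquad B=\Ric+2g .
\]
The level sets of $x$ are denoted by $\Sigma_x$, their unit normal towards infinity by $\nu$, and their mean curvature by $H$. For the metric $b$ one finds
\begin{equation}\label{background}
B=O(x^3),\qquad B(\nu,\nu)=O(x^4),\qquad S=O(x^4),\qquad \nabla^2V_0-V_0b=O(x^2).
\end{equation}

We consider connected oriented three-manifolds $M$ without boundary which are the union of such a collar and a compact set. A smooth metric $g$ on $M$ is \emph{admissible} if $S\ge0$, if $V_0S$ is integrable, and if $e=g-b$ and its first two derivatives are $O(x^s)$ for some $s>3/2$. Its mass, as in~\cite{CH,CDW}, is
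\begin{equation}\label{mass}
m(g)=\lim_{x\to0}\mathfrak m(x),\qquad
\mathfrak m(x)=x^{-3}\int_{\Sigma_x}\big(2e_{33}+x\partial_x(e_{11}+e_{22})\big)\,d\mu_h ,
\end{equation}
in a $b$-orthonormal frame with third vector $\nu$. The limit exists because the usual linearisation of $S$, together with \eqref{background}, gives
\begin{equation}\label{balance}
\int_{x_1\le x\le x_2}V_0S=\mathfrak m(x_1)-\mathfrak m(x_2)+o(1)\qquad(x_2\to0),
\end{equation}
with an error controlled by the decay of $e$ alone. We set
\[
m_0=m_0(h)=\inf\{m(g):\ (M,g)\ \text{admissible}\}.
\]
Admissible metrics exist: extend $b$ over a handlebody and solve the Yamabe problem~\cite{ACF}.

We call $g$ \emph{regular} if $g-b=O(x^{5/2})$ and $S=O(x^4)$, with no condition on the sign of $S$. For regular metrics
\begin{equation}\label{massH}
m(g)=-2\lim_{x\to0}\int_{\Sigma_x}x^{-1}(H_g-H_b)=-2\lim_{x\to0}\int_{\Sigma_x}x^{-1}B(\nu,\nu).
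\end{equation}
The first formula is the linearisation of $H$. The second follows from the Gauss-Bonnet theorem and the Gauss equation $B(\nu,\nu)=H-2-K_{\Sigma_x}+O(x^4)$, applied to $g$ and to $b$.

The powers $x^a$ with $-1<a<3$ are barriers for $\Delta-3$ near infinity, and this gives all decay rates of scalar functions stated below. In particular a regular metric has a unique positive \emph{eigenfunction} $W$ with $\Delta W=3W$ and $W=V_0+O(x^{3/2})$.

\subsection{Conformal rescalings}

All our comparisons with $m_0$ rest on the following:

\begin{Lemma}\label{Lconf}
Let $g$ be regular, and let $F=O(x^4)$ be a smooth function with $F\le S$ and
\begin{equation}\label{coercive}
\int F\varphi^2\ge-\int\big(4|\nabla\varphi|^2+12\varphi^2\big)\qquad\text{for all }\varphi\in H^1 .
\end{equation}
Then there is a regular admissible metric $\tilde g$ such that, for any smooth $\bar W=V_0+O(x^{3/2})$,
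\begin{equation}\label{compare}
m_0\le m(\tilde g)\le m(g)-\int\bar WF+\|F\|_{L^2}\big(\|\bar WF\|_{L^2}+\|(\Delta-3)\bar W\|_{L^2}\big).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{coercive} we can solve $(-8\Delta+24+F)v=-F$, with $v=O(x^{5/2})$ and $12\|v\|_{L^2}\le\|F\|_{L^2}$. The function $\phi=1+v$ satisfies $(-8\Delta+24+F)\phi=24$. Testing with its negative part and using the strong maximum principle gives $\phi>0$. For $\tilde g=\phi^4g$ we have
\[
\phi^5\tilde S=(S-F)\phi+6(\phi^5-5\phi+4)\ge0 .
\]
By \eqref{mass}, $m(\tilde g)-m(g)$ is the flux at infinity of $8(v\nabla\bar W-\bar W\nabla v)$. Hence
\begin{equation}\label{massconf}
m(\tilde g)=m(g)-\int\bar WF(1+v)+8\int v\,(\Delta-3)\bar W ,
\end{equation}
which implies \eqref{compare}.
\end{proof}

By the Sobolev inequality, \eqref{coercive} holds if $F$ is the sum of a function $\ge-1$ and a function of small $L^2$ norm, supported in a compact region where $g$ is uniformly equivalent to a fixed metric. This covers every application below.

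\begin{Corollary}
The infimum $m_0$ is unchanged if only regular admissible metrics are used.
\end{Corollary}

\begin{proof}
Let $g$ be admissible, with $s<2$ without loss of generality. Let $\chi_\epsilon=\chi(x/\epsilon)$ be a cut-off function equal to zero for $x\le\epsilon$ and to one for $x\ge2\epsilon$. The metric $g_\epsilon=b+\chi_\epsilon e$ is regular and has mass zero. Take $F=S(g_\epsilon)-\chi_\epsilon S(g)$, and let $\bar W$ be a fixed extension of $V_0$. By \eqref{balance}, $\int\bar WF\to-m(g)$ as $\epsilon\to0$. The last term of \eqref{compare} is at most $C\epsilon^{s-1}\epsilon^{s-2}$, which tends to zero.
\end{proof}

\section{A quantitative lower bound}\label{sSpin}

On hyperbolic space the function $\rho=1/x$ and the vector field $Z=\nabla\log\rho$ satisfy $|Z|=1$ and $\nabla Z=g-Z\otimes Z$. An upper bound on the mass forces an approximate version of this structure:

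\begin{Proposition}\label{Pspin}
There is a constant $C=C(h)$ with the following property. Every regular admissible $(M,g)$ carries a smooth function $\rho$ and a smooth vector field $J$ with $|J|\le\rho$ and $\dv J=3\rho$ such that, setting $Z=J/\rho$, we have $\rho=x^{-1}+O(x)$, $Z=\nu+O(x^2)$ and
\begin{equation}\label{spinest}
\int_{\{\rho>0\}}\rho\,\Big(|\nabla\log\rho-Z|^2+|\nabla Z-g+Z\otimes Z|^2+(1-|Z|^2)^2\Big)\le C\,\big(m(g)+C\big).
\end{equation}
In particular $m_0(h)>-\infty$.
\end{Proposition}

The proof occupies the rest of this section.

\subsection{The Witten spinor}

Choose a spin structure on $M$, with spinor bundle $\Sp$ of rank two. It induces one of the finitely many spin structures of $\Sigma$, so our constants may depend upon the latter. We normalise Clifford multiplication so that $X\cdot$ is Hermitian with square $|X|^2$, and $\langle\,,\rangle$ denotes the real part of the Hermitian product. For a section $\psi$ of $\Sp\otimes\C^N$ set
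\[
\hat\nabla_X=\nabla_X-\tfrac12X\cdot\,,\quad \hat D=e_i\cdot\hat\nabla_i,\quad
\rho=|\psi|^2,\quad J_i=\langle\psi,e_i\cdot\psi\rangle,\quad
\mathcal U_i=\langle\psi,\hat\nabla_i\psi-e_i\cdot\hat D\psi\rangle .
\]
Then $|J|\le\rho$, and the Lichnerowicz formula and direct differentiation give
\begin{gather}
\dv\mathcal U=|\hat\nabla\psi|^2-|\hat D\psi|^2+\tfrac14S\rho,\label{witten}\\
\nabla_i\rho-J_i=2\langle\psi,\hat\nabla_i\psi\rangle,\qquad
\nabla_iJ_j-\rho g_{ij}=2\langle e_j\cdot\psi,\hat\nabla_i\psi\rangle .\label{rhoJ}
\end{gather}

On the collar with metric $b$, parallel transport along $\nu$ identifies the $\pm1$ eigenbundles $\Sp_\pm$ of $\nu\cdot$ with the half-spinor bundles of $(\Sigma,h)$. Every unitary connection is induced by an embedding in a trivial bundle~\cite{NR}. Hence for some $N$ there is a unit section $s_0$ of $\Sp_+\otimes\C^N$ over $\Sigma$ such that, if $\theta_0\subset\C^N$ is the line with $s_0\in\Sp_+\otimes\theta_0$, then $\nabla s_0$ takes values in $\Sp_+\otimes\theta_0^\perp$. Tensoring $s_0$ with an embedding of $\Sigma$ in an open real hemisphere, we arrange that $\theta_0:\Sigma\to\C P^{N-1}$ is an embedding.

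With $e_A$ an orthonormal frame of $\Sigma$, the operator $\hat D$ of $b$ is
$\nu\cdot(1-x\partial_x)-\frac32+x\,e_A\cdot\nabla_A+O(x^2)$.
Its indicial roots are $-\frac12$ on $\Sp_+$ and $\frac52$ on $\Sp_-$. So with $s_1=\frac12e_A\cdot\nabla_As_0$ and a suitable $s_2$, the spinor
\[
\psi_0=(\varepsilon/x)^{1/2}(s_0+xs_1+x^2s_2)
\]
satisfies, for the metric $b$,
\begin{equation}\label{model}
\hat D\psi_0=O(x^{5/2}),\qquad \hat\nabla\psi_0=(\varepsilon x)^{1/2}\Theta_0+O(x^{3/2}),
\end{equation}
where $\Theta_0(\nu)=0$ and $\Theta_0(e_A)=\nabla_As_0-e_A\cdot s_1$. The constant $\varepsilon\in(0,1]$ will be chosen below.

We transfer $\psi_0$ to the metric $g$ by Gram-Schmidt orthonormalisation, starting with the vectors tangent to $\Sigma_x$, and cut it off in the interior. Then $\hat D\psi_0=O(x^2)$. We have $\hat D(\hat D+3)=\Delta-\frac34-\frac14S$, and by Kato's inequality $x^2$ is a barrier for this operator. There is therefore a solution of
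\[
\hat D\psi=0,\qquad \psi=\psi_0+O(x^2).
\]
By \eqref{rhoJ} it satisfies $\dv J=3\rho$. Since $s_1\in\Sp_-\otimes\theta_0^\perp$, we also have $\rho=\varepsilon/x+O(x)$ and $Z=\nu+O(x^2)$.

\subsection{Comparison with the model}

The integral of $|\hat\nabla\psi|^2$ diverges because of $\Theta_0$. We have no uniform control of the collar, so we will use the value of $\psi$ itself to locate a point relative to $\Sigma$.

Where $J\ne0$ let $n=J/|J|$, and split $\psi=\psi_++\psi_-$ into eigenspinors of $n\cdot$. The unit tensor $\zeta=\psi_+/|\psi_+|$ has rank one and determines a line $\theta\in\C P^{N-1}$. The fact that $J$ is parallel to $n$ says precisely that $\psi_-\in\Sp\otimes\theta^\perp$. We also introduce
\[
\Theta=\hat\nabla\psi/|\psi|,\qquad \Omega=\psi^1\wedge\psi^2\in\Lambda^2\C^N,
\]
where $\psi^1,\psi^2$ are the components of $\psi$ in any spin frame. Then $|\Omega|=|\psi_+||\psi_-|$ and, Clifford multiplication being trace-free,
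\begin{equation}\label{Omega}
1-|Z|^2=4|\Omega|^2/\rho^2,\qquad |d\Omega(X)|\le C\rho\,|\Theta(X)| .
\end{equation}

The unit tensors of rank one in $\C^2\otimes\C^N$ form a principal $SU(2)$ bundle over $\C P^{N-1}$. To $\zeta=\xi\otimes a$ attach the space of linear maps
\begin{equation}\label{type}
T:\R^3\to\xi\otimes a^\perp\qquad\text{with}\qquad T(n)=0,\quad e_i\cdot T(e_i)=0 .
\end{equation}
These spaces descend to a vector bundle over $\C P^{N-1}$, of which $\Theta_0$ is a section along the submanifold $\theta_0(\Sigma)$. We extend it to a smooth global section. Likewise $\Omega(\psi_0)=\varepsilon\Omega_0+O(x)$, and we extend $\Omega_0$ from $\theta_0(\Sigma)$ to a smooth function on $\C P^{N-1}$. These choices do not depend upon $(M,g)$ or $\varepsilon$.

Fix a cut-off function $\chi$ of $(\rho,|Z|)$, supported in $\{\rho>1,\,|Z|>\frac12\}$ and equal to one on $\{\rho\ge2,\,|Z|\ge\frac34\}$. From now on $\Theta_0$ and $\Omega_0$ denote the smooth fields $\chi\Theta_0(\zeta)$ and $\chi\Omega_0(\theta)$ on $M$. The deviation from the model is measured by
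\[
w_1=\Big|\Theta-\frac{\varepsilon\Theta_0}\rho\Big|,\qquad
w_2=\frac{|\Omega-\varepsilon\Omega_0|}\rho,\qquad
w_3=\frac1{(1+\rho)^2},\qquad w^2=w_1^2+w_2^2+w_3^2 .
\]
Note that $w_2$ is bounded. Estimates such as $O(w)$ are pointwise, with constants independent of $(M,g)$ and $\varepsilon$. By \eqref{type}, $\Theta_0$ is orthogonal to $\psi$ and to every $X\cdot\psi_+$. Thus \eqref{rhoJ} and \eqref{Omega} give
\begin{equation}\label{good1}
|\nabla\log\rho-Z|\le2w_1,\qquad \nabla Z-g+Z\otimes Z=O(w),\qquad 1-|Z|^2=O(w).
\end{equation}
In particular $w$ is bounded away from zero on the support of $d\chi$. Since $|d\chi|\le C(1+|\Theta|)$, it follows that $d\chi=O(w)$.

We now work on the support of $\chi$. Let $X'$ be the part of $X$ orthogonal to $n$, write $\nabla_Xn=X'+\vartheta X$, and set $\varphi=\psi_-/|\psi_+|$. The connection $\nabla'_X=\nabla_X-\frac12(\nabla_Xn)\cdot n\cdot$ preserves $n$. Write $\nabla'\zeta=iA\zeta+\dot\theta$, where $A$ is a real one-form and $\dot\theta$ is the component in $\Sp\otimes\theta^\perp$, which represents $d\theta$. Decomposing $\hat\nabla_X\psi/|\psi_+|$ according to the eigenvalue of $n\cdot$ and the splitting $\C^N=\theta\oplus\theta^\perp$, we find the components
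\begin{equation}\label{components}
\begin{aligned}
(+,\theta):&\quad \big(X\log|\psi_+|-\tfrac12\langle X,n\rangle+iA(X)\big)\zeta,\\
(+,\theta^\perp):&\quad \dot\theta(X)-(X'+\tfrac12\vartheta X)\cdot\varphi,\\
(-,\theta):&\quad \tfrac12(\vartheta X)\cdot\zeta+O(|\varphi|\,|d\theta(X)|).
\end{aligned}
\end{equation}
Both $\Theta$ and $\varphi$ are $O(w+\rho^{-1})$. As $|\varphi|\le1$, we also have $|\varphi|(w+\rho^{-1})=O(w)$. Moreover $|\vartheta|\le C(1+|\Theta|)$, because $n$ is a smooth function of $\psi/|\psi|$. The second line of \eqref{components} now gives the first two of the estimates
\begin{equation}\label{good2}
d\theta=O(w+\rho^{-1}),\qquad d\theta(n)=O(w),\qquad A=O(w),\qquad \vartheta=O(w).
\end{equation}
The last two follow from the first and third lines, in which $\Theta_0$ has no component.

\subsection{A divergence identity}

Let $\theta^k$ be the coordinates of $\theta$ under an embedding of $\C P^{N-1}$ in Euclidean space. There are vector fields $Y_k\perp n$, each equal to $\chi$ times a smooth equivariant function of $\zeta$, such that $\langle\Theta_0,\dot\theta\rangle=\sum_kY_k(\theta^k)$. By \eqref{type} the term $X'\cdot\varphi$ in \eqref{components} is orthogonal to $\Theta_0$. Since $|\psi_+|/|\psi|=1+O(|\varphi|^2)$, we obtain
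\[
\langle\Theta_0,\Theta\rangle=\sum_kY_k(\theta^k)+O(w^2+w/\rho).
\]
From \eqref{good2},
\[
\nabla_nY_k=O(w),\quad \nabla_{Y_k}n=Y_k+O(w),\quad \dv n=2+O(w),\quad \dv Y_k=O(w+\rho^{-1}).
\]
Set $\mathcal Y=\sum_k\big(Y_k(\theta^k)\,n-n(\theta^k)\,Y_k\big)$. Its divergence contains no second derivatives of $\theta$:
\[
\dv\mathcal Y=\sum_kd\theta^k\big([n,Y_k]+Y_k\dv n-n\dv Y_k\big).
\]
For $\rho\ge1$ we have $w^2+w/\rho=O(\rho w^2)$, because $w\ge w_3$. Hence, using also \eqref{good1},
\begin{equation}\label{null}
\dv\mathcal Y=\langle\Theta_0,\Theta\rangle+O(\rho w^2),\qquad
\dv\big(\rho^{-1}|\Theta_0|^2n\big)=\rho^{-1}|\Theta_0|^2+O(\rho w^2).
\end{equation}
Next, $|d\Omega(Z)|\le C\rho w_1$ since $\Theta_0(n)=0$, and $d\Omega_0(Z)=O(w)$. Together with $\dv J=3\rho$, $|Z|\le1$ and \eqref{good1}, this gives on all of $M$
\begin{equation}\label{positive}
\begin{aligned}
\dv(w_2^2J)&\ge\rho\,(w_2^2-Cw_1w_2-C\varepsilon w^2),\\
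\dv\big((1+\rho)^{-3}J\big)&\ge\rho\,(3w_3^2-6w_1w_3).
\end{aligned}
\end{equation}
The field $w_2^2J$ is $C^1$ at the zeros of $\psi$, near which it is homogeneous of degree two in $\psi$. Consider
\[
\mathcal X=\mathcal U-2\varepsilon\mathcal Y+\varepsilon^2\rho^{-1}|\Theta_0|^2n+\lambda\big(w_2^2+(1+\rho)^{-3}\big)J .
\]
By \eqref{witten} and \eqref{null} the first three terms complete the square $\rho w_1^2$. With \eqref{positive} and $S\ge0$ we find
\begin{equation}\label{divX}
\dv\mathcal X\ge\rho\big(w_1^2+\lambda(w_2^2+w_3^2)-C\lambda w_1(w_2+w_3)-C\varepsilon w^2\big)\ge\tfrac\lambda4\rho w^2,
\end{equation}
once first $\lambda$ and then $\varepsilon$ have been fixed small enough.

It remains to compute the flux of $\mathcal X$ through $\Sigma_x$. For the model $(b,\psi_0)$ we have $w=O(x^2)$. The same calculation, with \eqref{background} and \eqref{model}, then gives $\dv\mathcal X=O(x^3)$. This is integrable, so the model flux tends to a finite constant $C_0$.

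Passing from $(b,\psi_0)$ to $(g,\psi)$ changes $\mathcal X-\mathcal U$ by $O(x^{5/2})$, which contributes nothing, as $\Sigma_x$ has area $O(x^{-2})$. Further, $\mathcal U(\nu)=\langle\psi,\mathcal D\psi\rangle$, where
\[
\mathcal D=-\nu\cdot e_A\cdot\hat\nabla_A=D_{\Sigma_x}+\nu\cdot{}-\tfrac12H
\]
is symmetric on $\Sigma_x$, and the intrinsic Dirac operator $D_{\Sigma_x}$ exchanges $\Sp_+$ and $\Sp_-$. Since $\mathcal D\psi_0=O(x^{1/2})$, the terms containing $\psi-\psi_0$ are $O(x^{5/2})$ after an integration by parts. Since the $\Sp_-$ part of $\psi_0$ is $O(x^{1/2})$, the changes of $D_{\Sigma_x}$ and of the area element also contribute $O(x^{5/2})$. What is left is $-\frac12(H_g-H_b)\varepsilon/x$. By \eqref{massH} the flux of $\mathcal X$ tends to $C_0+\frac\varepsilon4m(g)$. Proposition~\ref{Pspin} follows from \eqref{divX} and \eqref{good1}, after dividing $\rho$ and $J$ by $\varepsilon$. \qed

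\section{A minimising sequence with curvature bounded in $L^2$}\label{sFlow}

For a positive function $U$ set
\[
\mathcal E(g,U)=\int U\Big(|B|^2+|U^{-1}\nabla^2U-g|^2+(|\nabla\log U|^2-1)^2\Big).
\]
We claim:

\begin{Proposition}\label{Pseq}
There are regular admissible manifolds $(M_j,g_j)$, with eigenfunctions $W_j$, and positive functions $U_j=V_0+O(x^{3/2})$ such that
\[
m(g_j)\to m_0,\qquad \mathcal E(g_j,U_j)\le C,\qquad \int\frac{(W_j-U_j)^2}{W_j}\to0 .
\]
\end{Proposition}

The constants in the asymptotic conditions are not asserted to be uniform in $j$.

\subsection{A differential inequality}

Let $c\ge40$ be a universal constant, to be fixed in Section~\ref{ssSurgery}. Given a regular admissible metric, put $\sigma=cS$ and solve
\[
\Delta V=(3+\sigma)V,\quad V=V_0+O(x^{3/2}),\qquad
\Delta P=(3+\sigma)P-3,\quad P=1+O(x^{5/2}).
\]
Then $0<V\le W$ and $0<P\le1$. We set
\[
U=VP,\qquad u=\log V,\qquad \beta=\nabla\log P,\qquad Y=\int\sigma V .
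\]
Every vector field whose divergence is integrated in this subsection is $o(x^2)$, so there are no boundary terms.

Use \eqref{massconf} with $F=S$ and $\bar W=V$. There $v\le0$, and we obtain
\begin{equation}\label{Ybound}
0\le Y\le c\,\big(m(g)-m_0\big).
\end{equation}
Integrating $\Delta(W-V)$, and then $V\Delta G-G\Delta V$ with $G=P\log P-P+1$, gives
\begin{equation}\label{Yid}
3\int(W-V)=Y,\qquad \int U|\beta|^2+3\int V(P-1-\log P)=\int\sigma V(1-P)\le Y .
\end{equation}
Consequently
\begin{equation}\label{WU}
\int\frac{(W-U)^2}W\le2\int(W-V)+2\int V(1-P)^2\le2Y .
\end{equation}

\begin{Lemma}\label{Ldiff}
Along the normalised Ricci flow $\partial_tg=-2B$ through regular admissible metrics of mass at most $m_0+1$ we have
\[
\dot Y\ge C^{-1}\mathcal E(g,U)-C,\qquad C=C(h).
\]
\end{Lemma}

\begin{proof}
\emph{The derivative of $Y$.} The volume form changes at the rate $-S$, and
\[
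\dot S=\Delta S+2|B|^2-4S,\qquad (3+\sigma-\Delta)\dot V=2\langle B,\nabla^2V\rangle-\dot\sigma V .
\]
As $(3+\sigma-\Delta)(1-P)=\sigma$, it follows that
\[
\dot Y=\int\big(\dot\sigma U+2(1-P)\langle B,\nabla^2V\rangle-S\sigma V\big).
\]
We integrate by parts, using $\dv(2B-Sg)=0$ and $\Delta U=2U(3+\sigma+\nabla u\cdot\beta)-3V$. Dropping the non-negative terms $2\sigma U$ and $3SV(1-P)$ leaves
\begin{equation}\label{Ydot}
\dot Y\ge\int U\big(2c|B|^2+2B(\nabla u,\beta)\big)+\Big(2-\frac1c\Big)I-3Y,\qquad
I=\int U\sigma(\sigma+\nabla u\cdot\beta).
\end{equation}

\emph{Comparison with the spinor.} Let $\rho,J,Z$ be as in Proposition~\ref{Pspin}. Let $\omega=\log(V/\rho)$, which is $O(x^2)$ at infinity and $+\infty$ at the zeros of $\rho$. Put $k(s)=\max(-2,\min(2,s))$ and $\Psi(\omega)=\int_0^\omega(e^s-1)k'(s)\,ds$. The divergence of $k(\omega)(\nabla V-J)-\Psi(\omega)J$ is
\[
k'(\omega)V\big(|\nabla\omega|^2+(\nabla\log\rho-Z)\cdot\nabla\omega\big)+3Ve^{-\omega}\int_0^\omega e^sk(s)\,ds+k(\omega)\sigma V .
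\]
The middle term is non-negative, and is at least $V/C$ where $|\omega|\ge1$. Integrating and using \eqref{spinest} and \eqref{Ybound},
\[
\int_{|\omega|<2}V|\nabla\omega|^2+\int_{|\omega|\ge1}V\le C .
\]
Let $\tilde Z=\chi(\omega)Z$, where $0\le\chi\le1$ equals one on $[-1,1]$ and is supported in $(-2,2)$, and set
\[
\alpha=\nabla u-\tilde Z=O(x^2),\qquad \gamma=\alpha+\beta=\nabla\log U-\tilde Z,\qquad \kappa=P^{-1}-1\ge0 .
\]
Let $\|\cdot\|$ be the norm of $L^2(U\,d\mu_g)$. Since $U\le V$, and $\alpha=\nabla\omega+\nabla\log\rho-Z$ where $|\omega|\le1$, we have shown that
\begin{equation}\label{Ztilde}
\|\nabla\tilde Z-g+\tilde Z\otimes\tilde Z\|+\|1-|\tilde Z|^2\|\le C,\qquad \|\alpha\|^2\le C+C\big\||\alpha|^2\big\| .
\end{equation}

\emph{Bochner identities.} Define the finite quantities
\[
\cH^2=\|\nabla\alpha\|^2+\|\nabla\beta\|^2,\qquad
\cN=1+\|B\|+\cH+\big\||\alpha|^2\big\|+\big\||\beta|^2+3\kappa\big\| ,
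\]
and write $T\approx T'$ if $\|T-T'\|\le C\cN^{1/2}$. By \eqref{Yid} and \eqref{Ztilde} we have $\alpha\approx0$, $\beta\approx0$ and $d\alpha\approx0$. The equations for $V$ and $P$ read
\begin{equation}\label{riccati}
\dv\alpha+|\alpha|^2\approx\sigma,\qquad \dv\beta+|\beta|^2=\sigma-3\kappa .
\end{equation}
For $X=\alpha$ or $X=\beta$, integrate the divergence of $U(\nabla_XX-X\dv X-\frac12|X|^2\gamma)$. The terms containing $\tilde Z$ or $dX$, and the term $(\Ric-B)(X,X)$, are $O(\cN^{3/2})$. Up to such errors,
\[
\int U\big(|\nabla X|^2+B(X,X)\big)=\int U\Big(\dv X\,(\dv X+\gamma\cdot X)+\tfrac12|X|^2(\dv\gamma+|\gamma|^2)\Big).
\]
By \eqref{riccati}, again up to $O(\cN^{3/2})$, the right-hand side equals $I-\frac32\int U\kappa|\alpha|^2$ for $X=\alpha$, and
\[
I-3\int U\kappa\big(\sigma+\tfrac12|\beta|^2\big)-3\int(1-P)\dv(V\beta)
\]
for $X=\beta$. The last integral is $\int U|\beta|^2\ge0$, so both expressions are at most $I$. We average the two resulting inequalities and insert them in \eqref{Ydot}:
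\begin{equation}\label{Ydot2}
\dot Y\ge2c\|B\|^2+\tfrac12\cH^2+\int UB(\gamma,\gamma)-\frac1{2c}\int U\big(B(\alpha,\alpha)+B(\beta,\beta)\big)-C\cN^{3/2}.
\end{equation}
Integrating $\dv(U|\gamma|^2\gamma)$ gives the first of the following estimates, and \eqref{riccati} with $|\sigma|\le\sqrt3\,c|B|$ gives the second:
\[
\big\||\gamma|^2\big\|\le6\cH+C\cN^{1/2},\qquad
\big\||\alpha|^2\big\|+\big\||\beta|^2+3\kappa\big\|\le4c\|B\|+3\cH+C\cN^{1/2}.
\]
Hence $\cN\le C(1+\|B\|+\cH)$, and since $c\ge40$, \eqref{Ydot2} yields
\[
\dot Y\ge(2c-2)\|B\|^2-8\|B\|\cH+\tfrac12\cH^2-C\cN^{3/2}\ge C^{-1}\cN^2-C .
\]
Finally $\nabla\log U=\tilde Z+\gamma$ and \eqref{Ztilde} show that $\mathcal E(g,U)\le C\cN^2$.
\end{proof}

\subsection{Surgeries}\label{ssSurgery}

We use Perelman's Ricci flow with surgery~\cite{Perelman}, as constructed for complete orientable three-manifolds of bounded geometry by Bessi\`eres, Besson and Maillot~\cite[Sections~3--5]{BBM}. After normalising the flow, the construction provides the following. Given the initial metric, there is $r>0$ such that for every sufficiently small $\delta>0$ a flow with finitely many surgery times exists on $[0,1]$. It is complete with bounded curvature, and:
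\begin{enumerate}
\item[(i)] The condition $S\ge0$ is preserved.
\item[(ii)] With a universal constant $C_1$, we have $|\nabla R|^2\le C_1R^3$ and $|\Delta R|+|\mathrm{Riem}|^2\le C_1R^2$ where $R\ge r^{-2}$, and $|\mathrm{Riem}|\le C_1r^{-2}$ elsewhere.
\item[(iii)] A surgery cuts along the middle spheres of disjoint $\delta$-necks of radius comparable to a number $\hh\le\delta$, attaches almost standard caps, and discards some components of positive scalar curvature.
\end{enumerate}
There is no need to cut a neck both of whose sides are retained, and we do not. Each retained cap then replaces half of a $\delta$-neck, so that it lowers the volume by at least $\hh^3$.

We start with a regular admissible metric and follow only the component containing the collar. Until the proof of Proposition~\ref{Pseq}, constants may depend upon the initial metric, but not upon $\delta$.

There is a collar $\{x\le x_1\}$ which is never affected by surgery, and on which $g(t)-b=O(x^{5/2})$ and $S=O(x^4)$ uniformly. Indeed, suppose this holds up to some time. By (ii) the curvature on a smaller collar stays below $Cr^{-2}$ for a further time comparable to $r^2$, so no cut occurs there, and Shi's local estimates bound its derivatives. We have $|(\partial_t-\Delta)B|\le C|B|$ and $|(\partial_t-\Delta)S|\le C(S+|B|^2)$. Comparison with $Ae^{At}x^{5/2}$ and $Ae^{At}x^4$, for large $A$, and linear parabolic estimates propagate the decay of $B$ and $S$. Finitely many such steps cover $[0,1]$.

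The Bianchi identity shows that $\nu(B_{33})+3B_{33}$ is a tangential divergence up to $O(x^4)$. Differentiating \eqref{mass} therefore gives $\partial_t\mathfrak m=2\int_{\Sigma_x}x^{-1}B(\nu,\nu)+o(1)$. By \eqref{massH} we recover the formula of Balehowsky and Woolgar~\cite{BW},
\begin{equation}\label{massflow}
m(g(t))=e^{-t}m(g(0)).
\end{equation}

\begin{Lemma}\label{Ljump}
If the universal constant $c$ is large enough, then the sum of the absolute values of the jumps of $Y$ at the surgery times is at most $C\hh$.
\end{Lemma}

\begin{proof}
Let $M'$ be the complement of $\{x<x_1\}$. Its volume does not increase, so it is bounded and there are at most $C\hh^{-3}$ surgeries. A cut-off of $V_0$ plus a large constant is an upper barrier for $V$, so $V\le C$ on $M'$. We choose $c$ so that, by (ii), $\Delta R^{-3}\le\sigma R^{-3}$ where $R\ge r^{-2}$. The maximum principle on that set gives $V\le C(1+S)^{-3}$ on $M'$.

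Let $V^\mp$ be the functions just before and just after a surgery. The two manifolds have a common part $\mathcal O$, containing the collar and bounded by spheres on which $V^\pm\le C\hh^6$. By the maximum principle $|V^+-V^-|\le C\hh^6$ on $\mathcal O$, and $V^\pm\le C\hh^6$ outside $\mathcal O$. Now $S\min(\hh^6,S^{-3})\le\hh^4$, and the integral of $S$ over the collar is bounded. Each jump is thus at most $C\hh^4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pseq}]
Let $T>0$ be small. Start the flow at a regular admissible metric of mass at most $m_0+T$, and choose $\delta$ so that the jumps in Lemma~\ref{Ljump} add up to at most $T$. By \eqref{massflow} and \eqref{Ybound}, on $[0,T]$ we have $m\le m_0+CT$ and $0\le Y\le CT$, with $C=C(h)$. Lemma~\ref{Ldiff} gives $\int_0^T\mathcal E\,dt\le CT$, so $\mathcal E\le C$ at some time in $[0,T]$. Take these metrics for $T=1/j$, and use \eqref{WU}.
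\end{proof}

\section{Static ground states}\label{sStatic}

We can now state the first main result.

\begin{Theorem}\label{Tmain}
Let $h$ be any smooth metric on a closed connected oriented surface $\Sigma$. There exist a complete connected oriented three-manifold $(M,g)$ without boundary and a proper function $V:M\to(0,\infty)$ with the following properties.
\begin{enumerate}
\item The static vacuum equations hold:
\begin{equation}\label{static}
\nabla^2V=V(\Ric+3g),\qquad \Delta V=3V .
\end{equation}
\item The region where $V$ is large is a smoothly conformally compact collar over $\Sigma$, on which $g=b+O(x^3)$ and $V=V_0+O(x^2)$.
\item We have $|\nabla\log V|^2\le3$, and the curvature is bounded by a universal constant.
\item The mass is the infimum of the masses of all admissible metrics:
\begin{equation}\label{ground}
m_0(h)=m(g)=-2\int_MV\,|\Ric+2g|^2 .
\end{equation}
\end{enumerate}
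\end{Theorem}

We refer to the solutions constructed in the proof as \emph{ground states}.

\subsection{The limit}

We take the sequence of Proposition~\ref{Pseq} and pass to the optical metrics $\hat g_j=U_j^{-2}g_j$, with $z_j=1/U_j$. In the coordinates of the collar, $\hat g_j$ is even in $x$ up to $O(x^{5/2})$. It therefore extends to a $C^2$ metric on the double of $\bar M_j=M_j\cup\Sigma$, and it induces $h$ on $\Sigma$. Dropping the index, and writing $T=U^{-1}\nabla^2U-g$ and $q=|\nabla\log U|^2_g$, we have
\begin{equation}\label{optical}
\widehat{\Ric}=B+T+(\tr T+2-2q)g,\qquad \hat\nabla^2z=z\big((q-1)g-T\big),\qquad |dz|^2_{\hat g}=q .
\end{equation}
From now on hats refer to the optical metric. In this subsection and the next, so do norms, balls $\Ball(p,r)$ and volumes $|\cdot|$. The bound on $\mathcal E$ says that, for some function $f$,
\begin{equation}\label{L2}
|\widehat{\Ric}|\le f,\qquad |\hat\nabla^2z|\le zf,\qquad |q-1|\le z^2f,\qquad \int f^2d\mu_{\hat g}\le C .
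\end{equation}

On the double let $\mathsf v(p)=\inf_{s\le1}s^{-3}|\Ball(p,s)|$. We first show that $\mathsf v\ge1/C$ on $\Sigma$. For $p\in\Sigma$ and $r\le1$ let $\eta=\chi(\hat d(p,\cdot)/r)\chi(z/r)$, where $\chi$ equals one on $[0,\frac12]$ and zero on $[1,\infty)$. Since $\hat d\le d_h$ on $\Sigma$, and $\hat\nabla z$ is the inner unit normal there, \eqref{L2} gives
\[
\frac{r^2}C\le\int_\Sigma\eta=-\int_{\bar M_j}\widehat{\dv}(\eta\hat\nabla z)\le\frac Cr|\Ball(p,r)|+Cr|\Ball(p,r)|^{1/2},
\]
whence $|\Ball(p,r)|\ge r^3/C$.

If $\mathsf v(p)\ge a$, then by Lemma~\ref{Lvol} and \eqref{L2} the function $\mathsf v$ has a positive lower bound on a ball around $p$, with bound and radius depending only upon $a$ and $C$. In dimension three, such a volume bound and an $L^2$ curvature bound provide harmonic charts of definite size, in which the metric is uniformly positive and bounded in $W^{2,2}\subset C^{1/2}$~\cite{Anderson,Petersen}. At points of $\Sigma$ we average the chart with the reflection of the double, so that the reflection becomes $y^3\mapsto-y^3$. In such a chart $\bar M_j$ is $\{y^3\ge0\}$, and $\hat g_{3A}=0$ on $\Sigma=\{y^3=0\}$.

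Let $\mathcal K_j(k)$ be the set of points of $\bar M_j$ which can be joined to $\Sigma$ by a path of length at most $k$ along which $\mathsf v\ge1/k$. It is covered by a bounded number of the above charts. The usual patching of charts~\cite{Anderson,Petersen} and a diagonal subsequence give a connected oriented manifold $\bar M=M\cup\Sigma$, with a possibly incomplete $W^{2,2}_{\rm loc}$ metric $\hat g$ inducing $h$ on the boundary $\Sigma$. They also give embeddings $\Phi_j$ into $\bar M_j$ of open sets exhausting $\bar M$, taking $\Sigma$ onto $\Sigma$, such that
\begin{equation}\label{maximal}
\Phi_j^*\hat g_j\rightharpoonup\hat g\ \text{ in }W^{2,2}_{\rm loc},\qquad
\mathcal K_j(k)\subset\Phi_j(\mathcal K(k))\ \text{ for large }j,
\end{equation}
with $\mathcal K(k)\subset\bar M$ compact. We usually suppress $\Phi_j$.

By \eqref{L2} the functions $\log(1+z_j)$, which vanish on $\Sigma$, are bounded in $W^{1,4}_{\rm loc}$, hence locally bounded. Then $z_j$ is bounded in $W^{2,2}_{\rm loc}$, and a subsequence converges weakly to some $z\ge0$. The inequalities \eqref{L2} pass to the limit.

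Suppose that $z(p)=0$, and centre a chart at $p$. Morrey's inequality and \eqref{L2} give $\sup z\le Cr+Cr^{1/4}\sup z$ on the coordinate ball, or half-ball, of radius $r$. Thus $z\le Cr$ there for small $r$. The Christoffel symbols being in $L^6$, \eqref{L2} then gives $\int|\partial^2z|^2\le Cr^2$ on this ball. So there is a linear function $\ell_r$ with
\begin{equation}\label{linear}
\|r^{-1}z(r\,\cdot)-\ell_r\|_{W^{2,2}}\le Cr^{1/2},\qquad |d\ell_r|_{\hat g(p)}=1+O(r^{1/2}),
\end{equation}
on the unit ball or half-ball. At an interior point this contradicts $z\ge0$. Hence $z>0$ on $M$, and we can define
\[
V=1/z,\qquad g=V^2\hat g .
\]
Then $g_j\rightharpoonup g$ in $W^{2,2}_{\rm loc}(M)$. By Proposition~\ref{Pseq}, $W_j\to V$ locally in measure. Harnack's inequality and elliptic estimates improve this to weak convergence in $W^{2,2}_{\rm loc}$, and $\Delta V=3V$.

Let $k$ be a symmetric tensor with smooth components, compactly supported in an interior chart. We apply Lemma~\ref{Lconf} to $g_j+\lambda k$, with $F=S(g_j+\lambda k)-S(g_j)$ and $\bar W=W_j$. All $L^2$ norms in \eqref{compare} are $O(|\lambda|)$, uniformly in $j$, so
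\[
m_0\le m(g_j)-\lambda\int W_j\,DR_{g_j}(k)\,d\mu_{g_j}+C\lambda^2,
\]
where $DR$ is the linearised scalar curvature. Letting $j\to\infty$, and then $\lambda\to0$ from either side, we obtain $\int V\,DR_g(k)\,d\mu_g=0$. Thus $\nabla^2V-(\Delta V)g-V\Ric=0$, which is \eqref{static}. In particular $S=0$ and $T=B$, and \eqref{optical} becomes
\begin{equation}\label{system}
\widehat{\Ric}=-2z^{-1}\hat\nabla^2z,\qquad z\hat\Delta z=3(|dz|^2_{\hat g}-1).
\end{equation}
In harmonic coordinates, the second equation improves the regularity of $z$ and then the first improves that of $\hat g$: from $W^{2,2}$ to $W^{2,3}$, to all $W^{2,p}$, and on to $C^\infty$, with interior estimates. We may now take the $\Phi_j$ smooth in the interior.

\subsection{The conformal boundary}

At points $p\in\Sigma$ the estimate \eqref{linear} holds uniformly, and as $z$ vanishes on $\Sigma$ we can take $\ell_r=y^3/|dy^3|_{\hat g(p)}$. The system \eqref{system} is invariant under scaling. We apply its interior estimates on balls of radius comparable to $y^3$, and interpolate with \eqref{linear} and the $C^{1/2}$ bound on $\hat g$. For all $k\ge1$ this gives
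\[
|\partial^k\hat g|+|\partial^{k+1}z|\le C_k\,(y^3)^{1/4-k}.
\]
Smooth coordinates of $(\Sigma,h)$ are $C^{1,1/2}$ functions of $(y^1,y^2)$, because isometries of $C^{1/2}$ metrics are of class $C^{1,1/2}$~\cite{Taylor}. We extend them to the interior by convolution with an even mollifier at scale $y^3$, and use $z$ as the third coordinate. In these coordinates the four-dimensional Einstein metric $G=V^2dt^2+g$ satisfies
\[
G-z^{-2}(dz^2+dt^2+h)=O(z^{1/4})
\]
in the $G$-norm, together with all covariant derivatives.

Biquard and Herzlich~\cite[Th\'eor\`eme~1]{BiH} show that an Einstein metric on a half-ball which approaches $z^{-2}(dz^2+\gamma)$, with $\gamma$ smooth, at some positive rate in the weighted $C^{1,\alpha}$ norm has the Fefferman-Graham expansion in suitable coordinates. In dimension four this expansion has no logarithms~\cite{FG}. The normal form associated with $\gamma=dt^2+h$ is unique. The local coordinates therefore fit together, and the isometries $t\mapsto\pm t+\text{const}$ keep their form in them. The expansion now reads $g=b+O(x^3)$, $V=V_0+O(x^2)$. In particular $\hat g$ is smooth up to $\Sigma$, which is totally geodesic.

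The maximum principle for the $W_j$ shows that $V$ is bounded outside the collar.

\subsection{The mass}\label{ssMass}

Let $0\le\eta\le1$ be locally constant, equal to zero or one, outside a compact subset of $M$. On that subset $g_j\to g$ uniformly and in $W^{1,4}$, with a $W^{2,2}$ bound. Since $S(g_j)\ge0$ and $S(g)=0$, the metric $g^\eta=\eta g_j+(1-\eta)g$ satisfies
\begin{equation}\label{glue}
S(g^\eta)\ge F_j:=S(g^\eta)-\eta S(g_j),\qquad \|F_j\|_{L^2}\to0 .
\end{equation}

First let $\eta$ vanish on the collar and on any given compact set, and equal one outside a compact subset of $\bar M$. This defines regular metrics $g'_j$ on $M_j$, of mass $m(g)$. Their eigenfunctions are bounded by a cut-off of $V_0$ plus a constant independent of $j$. Lemma~\ref{Lconf} gives $m_0\le m(g)$.

For the opposite inequality we attach the asymptotic region of $g_j$ to an arbitrary regular admissible manifold $(M',g')$, with eigenfunction $W'$. On $\{\epsilon\le x\le2\epsilon\}$ we interpolate from $g'$ to $g$, using $g_\epsilon=g+\chi_\epsilon(g'-g)$. The function $F_\epsilon=S(g_\epsilon)-\chi_\epsilon S(g')$ is $O(\epsilon^{5/2})$, and by \eqref{balance}
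\[
\int V_0F_\epsilon=m(g)-m(g')+o(1).
\]
On $\{\epsilon/3\le x\le\epsilon/2\}$ we interpolate from $g$ to $g_j$ as in \eqref{glue}, and beyond that we continue with $g_j$. The resulting metric is regular, with mass $m(g_j)$ and with $S\ge F_\epsilon+F_j$. Let $\bar W$ be obtained from $W'$, $V$ and $W_j$ by the same interpolations. As $j\to\infty$, the last term of \eqref{compare} becomes at most $C\epsilon^{3/2}\epsilon^{1/2}$. Letting then $\epsilon\to0$, we find
\[
m_0\le m_0-m(g)+m(g').
\]
Since $m_0$ is finite, $m(g)\le m(g')$. Hence $m(g)=m_0$.

\subsection{Completeness}

Let $\mathfrak d(p)$ be the supremum of the radii of those optical balls around $p$ which are relatively compact in $\bar M$. We claim that the optical volumes satisfy
\begin{equation}\label{codim4}
|\{\mathfrak d<r\}|\le Cr^4,\qquad |\{\hat d(\cdot,\Sigma)\le L\}|\le CL^4\qquad(r\le1\le L).
\end{equation}
The second bound is Lemma~\ref{Lvol} with $s\to0$. For the first, note that if $\mathfrak d(p)<r$, then by \eqref{maximal} the balls $\Ball(\Phi_j(p),r)$ contain points at which $\mathsf v\to0$. A compact subset of $\{\mathfrak d<r\}$ is thus mapped into the $3r$-neighbourhood of a fixed finite number of such points. We divide this neighbourhood into Voronoi cells, which are disjoint and star-shaped, apply Lemma~\ref{Lvol} to each, and let $j\to\infty$.

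\begin{Lemma}\label{Lmax}
Let $f\ge0$ be a locally Lipschitz function on $M$ which vanishes near $\Sigma$, with $\dv(V\nabla f)\ge0$ and $\int Vf^4d\mu_g<\infty$. Then $f=0$.
\end{Lemma}

\begin{proof}
For $\eta$ with compact support in $\bar M$,
\[
\int V\eta^2|\nabla f|^2\le4\int Vf^2|\nabla\eta|^2\le4\Big(\int_{d\eta\ne0}Vf^4\,d\mu_g\Big)^{1/2}\Big(\int|d\eta|_{\hat g}^4\,d\mu_{\hat g}\Big)^{1/2}.
\]
It suffices to find such functions, eventually equal to one on each compact set, for which the last integral is bounded. With $\mathcal K\subset\bar M$ compact, take
\[
\eta=\chi\big(\hat d(\cdot,\Sigma)/L\big)\,\min\big(1,L\,\hat d(\cdot,\bar M\setminus\mathcal K)\big).
\]
The gradient of the first factor gives a bounded contribution by \eqref{codim4}. Within the finite-volume set $\{\hat d(\cdot,\Sigma)\le L\}$, the $1/L$-neighbourhoods of $\bar M\setminus\mathcal K$ decrease, as $\mathcal K$ exhausts $\bar M$, to a subset of $\{\mathfrak d\le1/L\}$. For large $\mathcal K$ their volume is therefore at most $CL^{-4}$, and the second factor gives a bounded contribution too. Now let $L\to\infty$.
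\end{proof}

Write $u=\log V$, $q=|\nabla u|^2$ and $\Delta_V=V^{-1}\dv(V\nabla\,\cdot\,)$. The static equations give
\begin{equation}\label{bochner}
B=\nabla^2u+du\otimes du-g,\qquad \Delta u=3-q,\qquad \tfrac12\Delta_Vq=|\nabla^2u|^2+q(q-3).
\end{equation}
By \eqref{L2}, $\int V(|B|^2+(q-1)^2)<\infty$. By Kato's inequality Lemma~\ref{Lmax} applies to $(\sqrt q-\sqrt3)_+$, so $q\le3$.

The norm of the Weyl tensor of $G$ is a constant multiple of $|B|$. Its Bochner formula and the refined Kato inequality for Einstein four-manifolds~\cite{BKN} give $\Delta_V|B|^{1/2}\ge-C(|B|^{1/2}+|B|^{3/2})$ where $B\neq0$. By \eqref{bochner}, $\Delta_Vq\ge|B|^2-C$. Lemma~\ref{Lmax} therefore applies to $(q+|B|^{1/2}-A)_+$, with a large universal constant $A$. This proves point~3 of the theorem.

Suppose that $g$ is not complete. Then there is a unit-speed geodesic $\gamma:[0,d)\to M$ which leaves every compact set, and such that the exponential map at $p=\gamma(0)$ is defined on the open ball $\tilde\Ball$ of radius $d$. Moving $p$ along $\gamma$, we make $d$ so small that this map is an immersion, that $\tilde\Ball$ is geodesically convex for the pulled-back metric, and that its Jacobi fields are nearly Euclidean. Since $q\le3$, the metrics $g$ and $\hat g$ are uniformly equivalent on the image. The $g$-ball $D_s$ of radius $s/2$ around $\gamma(d-s)$ thus lies in $\{\mathfrak d<Cs\}$, and has volume at most $Cs^4$.

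On the other hand, the corresponding ball $\tilde D_s\subset\tilde\Ball$ has volume at least $s^3/C$. Let $O$ be a fixed neighbourhood of the origin on which the exponential map is injective. The vectors in $TO$ of length at most $2d$ whose geodesics in $\tilde\Ball$ end in $\tilde D_s$ form a set of Liouville measure at least $s^3/C$. We view it as a subset of $TM$. The time-one geodesic flow maps it injectively, preserving the measure, into the vectors of length at most $2d$ based in $D_s$. So $D_s$ has volume at least $s^3/C$, which is a contradiction for small $s$. Hence $g$ is complete.

By Laplacian comparison there is a universal $a>0$ such that $1+a\,d(p,\cdot)^2$ is a supersolution for $\Delta-3$ on the unit $g$-ball around any $p$. Therefore
\begin{equation}\label{growth}
\max_{d(p,\cdot)\le1}V\ge(1+a)V(p).
\end{equation}
As $V$ is bounded outside the collar, its upper limit at infinity there must be zero. So $V$ is proper. For regular values $v<v'$ of $V$, \eqref{bochner} gives
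\begin{equation}\label{flux}
\int_{V=v}|\nabla u|+\int_{v<V<v'}(3-q)=\int_{V=v'}|\nabla u| .
\end{equation}
In particular the flux of $B(\nabla V)$ through $\{V=v\}$ is $O(v)$ as $v\to0$. Integrating the classical identity $\dv(B(\nabla V))=V|B|^2$ (see~\cite{GW,CGP}) and using \eqref{massH}, we obtain \eqref{ground}. This finishes the proof of Theorem~\ref{Tmain}. \qed

\section{Solutions without horizons}\label{sEnds}

We now determine the geometry of the region where $V$ is small. Let $\gen$ be the genus of $\Sigma$.

\begin{Theorem}\label{Tends}
A ground state is the union of a compact set, the collar, and finitely many (possibly no) ends $[0,\infty)\times\Sigma_i$, where $\Sigma_i$ is a closed surface of genus $\gen_i\ge2$. Along these ends
\[
V\to0,\qquad |\nabla\log V|^2\to3,\qquad \nabla^2\log V\to0,
\]
and the Gauss curvature of the level sets of $V$ tends to $-3$. The map $\pi_1(\Sigma)\to\pi_1(\bar M)$ is onto, and $\sum\gen_i\le\gen$.

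There is, moreover, a universal constant $\ell_0>0$ with the following property. If $K=-1$, and the closed geodesics of length at most $\ell_0$ span a subspace of dimension $k$ in $H_1(\Sigma;\R)$, then
\begin{equation}\label{genera}
\sum\gen_i\le\gen-k .
\end{equation}
\end{Theorem}

By a \emph{static soliton} we mean a smoothly conformally compact solution of \eqref{static}, without boundary and with $V>0$.

\begin{Corollary}\label{Csphere}
For every metric $h$ on the sphere, respectively on the torus, there is a static soliton on the ball, respectively on the solid torus, with conformal infinity $-dt^2+h$. It has the least mass among all admissible metrics on all manifolds.
\end{Corollary}

\begin{Corollary}\label{Cgenus}
Let $(\Sigma,h)$ be a hyperbolic surface of genus $\gen\ge2$ with $\gen-1$ homologically independent closed geodesics of length at most $\ell_0$. Then there is a static soliton on the handlebody of genus $\gen$ with conformal infinity $-dt^2+h$. It has the least mass among all admissible metrics on all manifolds.
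\end{Corollary}

\begin{proof}[Proof of Corollaries~\ref{Csphere} and~\ref{Cgenus}]
In both cases $\sum\gen_i\le1$, so there are no ends $\Sigma_i$. Thus $\bar M$ is compact and its boundary carries its fundamental group. By the loop theorem and the Poincar\'e conjecture it is a handlebody.
\end{proof}

Surfaces as in Corollary~\ref{Cgenus} exist in every genus, as one sees in Fenchel-Nielsen coordinates. We also obtain the sign of $m_0$ conjectured in~\cite{CDW}:

\begin{Corollary}
We have $m_0(h)<0$ unless $h$ is a round metric on the sphere.
\end{Corollary}

\begin{proof}
If $m_0\ge0$, then $B=0$ by \eqref{ground}. By \eqref{bochner} this excludes the ends $\Sigma_i$. So $V$ has a minimum and $\nabla^2V=Vg$. By~\cite{Tashiro}, $(M,g)$ is hyperbolic space and $V$ is a multiple of the hyperbolic cosine of the distance to a point. Hence $h$ is round.
\end{proof}

We turn to the proof of Theorem~\ref{Tends}.

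\subsection{The ends}

Since $G$ is Einstein with universally bounded curvature, all derivatives of its curvature are universally bounded. As $M$ is totally geodesic for $G$, the same holds for the curvature of $g$ and, by \eqref{bochner}, for the derivatives of $u$. The next lemma uses in an essential way that the mass is minimised over all topologies.

\begin{Lemma}\label{Linj}
The injectivity radius of a ground state has a universal positive lower bound.
\end{Lemma}

\begin{proof}
Otherwise take a sequence of ground states with base points at which the injectivity radius tends to zero, and rescale it to one. A subsequence converges smoothly to a complete, non-compact, orientable flat manifold other than $\R^3$. This is a line bundle over a torus or a Klein bottle, or the quotient of $\R^3$ by a screw motion.

Each of these contains an embedded flat torus, of constant mean curvature $H_0\ge0$, with a simple closed geodesic whose length $\ell$ satisfies $2\pi/\ell>H_0$. In the first two cases take a totally geodesic torus. In the last, take the torus at a large distance $\varrho$ from the axis: it has $H_0=1/\varrho$ and area $O(\varrho)$, so its shortest closed geodesic has length $O(\varrho^{1/2})$.

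Let $D$ be a spherical cap of circumference $\ell$ and small curvature. A quotient $\mathcal T$ of $D\times\R$ by a screw motion is a solid torus with $R>0$, whose boundary is isometric to our torus and has mean curvature larger than $H_0$. These inequalities survive small perturbations. Hence some ground state $(M,g)$ of the sequence contains a torus, of mean curvature $H$, which is isometric to the boundary of a solid torus $\mathcal T$ with $R>0$ and with boundary mean curvature larger than $|H|$.

Take the metrics $g'_j$ of Section~\ref{ssMass}, equal to $g$ on a connected region containing the collar and this torus. Cut along the torus, attach a copy of $\mathcal T$ to each side, and keep the component containing the collar. The jumps of the mean curvature have the sign required for Miao's smoothing~\cite{Miao}. It yields $C^0$-close smooth metrics, changed only within distance $\delta$ of the cuts, with scalar curvature bounded from below independently of $\delta$. Their mass is $m(g)=m_0$, and for small $\lambda>0$
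\[
S\ge F_j+F^\delta+\lambda\eta .
\]
Here $F_j$ and $F^\delta$ tend to zero in $L^2$ as $j\to\infty$ and $\delta\to0$, and $\eta\ge0$ is a fixed bump function in a copy of $\mathcal T$ joined to the collar by a fixed path. By barriers on the collar and Harnack's inequality, the eigenfunctions of these metrics are uniformly bounded from above outside the collar, and from below on the support of $\eta$. Lemma~\ref{Lconf} gives $m_0\le m_0-\lambda/C+C\lambda^2$, which is absurd for small $\lambda$.
\end{proof}

By \eqref{flux} the non-negative Lipschitz function $3-q$ is integrable outside the collar. By Lemma~\ref{Linj} it therefore tends to zero with $V$, and by interpolation so do its derivatives. Equation~\eqref{bochner} then gives $\nabla^2u\to0$ and $\Ric-du\otimes du+3g\to0$. By the Gauss equation the curvature of the level sets of $V$ tends to $-3$.

In particular $V$ has no small critical values. As $V$ is proper, for small $v$ the set $\{V\le v\}$ is the product of a half-line with the compact surface $\{V=v\}$. The components $\Sigma_i$ of this surface are orientable and negatively curved, so $\gen_i\ge2$.

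\subsection{The topology}

The optical metric is complete on $\bar M$, since $g$ is complete and $V$ is bounded outside the collar.

\begin{Lemma}\label{Ldelay}
In every connected covering of $(\bar M,\hat g)$ the boundary is connected, and the optical distance between boundary points equals their distance within the boundary.
\end{Lemma}

\begin{proof}
Let $p$ be a boundary point, and let $\varphi$ be a bounded smooth function on the boundary with $|d\varphi|<1$. Both claims follow if $\varphi(p')-\varphi(p)\le\hat d(p,p')$ for all such $\varphi$ and all boundary points $p'$. So suppose that $\hat d(p,\cdot)-\varphi$ attains its minimum over the boundary at $p'\ne p$, and let $\gamma:[0,L]\to\bar M$ be a minimising geodesic from $p$ to $p'$, in the covering. As $|d\varphi|<1$, it does not lie in the boundary. The boundary being totally geodesic, $\gamma$ meets it only at the endpoints, and transversally.

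Let $f(0)=0$, and let $E_1,E_2$ be parallel orthonormal fields normal to $\gamma$. By transversality each $fE_a$ is the normal part of a variation whose endpoint moves in the boundary. Adding the two second variations,
\[
\mathcal I(f):=\int_0^L\big(2\dot f^2-\widehat{\Ric}(\dot\gamma,\dot\gamma)f^2\big)\,ds\ge-Cf(L)^2 .
\]
By \eqref{system}, $2\ddot z+\widehat{\Ric}(\dot\gamma,\dot\gamma)z=0$ along $\gamma$, with $z(0)=z(L)=0$ and $\dot z(L)<0$. Hence $\mathcal I(z+\lambda s/L)=4\lambda\dot z(L)+O(\lambda^2)$, a contradiction for small $\lambda>0$.
\end{proof}

For the universal covering the lemma says that $\pi_1(\Sigma)\to\pi_1(\bar M)$ is onto. Now $M$ is the interior of a compact oriented manifold with boundary $\Sigma\cup\bigcup\Sigma_i$, and by Poincar\'e duality $b_1(M)\ge\gen+\sum\gen_i$. If $k'$ is the dimension of the kernel of $H_1(\Sigma;\R)\to H_1(\bar M;\R)$, then $b_1(M)=2\gen-k'$, and so $\sum\gen_i\le\gen-k'$. Theorem~\ref{Tends} is thus a consequence of the following:

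\begin{Lemma}
There is a universal $\ell_0>0$ such that, when $K=-1$, every closed geodesic $\Gamma\subset\Sigma$ of length $\ell\le\ell_0$ is null-homologous in $\bar M$.
\end{Lemma}

\begin{proof}
We may assume that $\Gamma$ is primitive. For small $\ell_0$ it is then simple, with an embedded collar of half-width one.

We need two estimates. First, $q\le3$ and iteration of \eqref{growth} give, with a universal constant,
\begin{equation}\label{depth}
z/\sqrt3\le\hat d(\cdot,\Sigma)\le Cz .
\end{equation}
Second, $Q=|\nabla V|^2-V^2$ satisfies $\dv(V^{-1}\nabla Q)=2V|B|^2\ge0$. It tends to $-K=1$ at $\Sigma$ and to zero at the other ends. So $Q\le1$, that is, $|dz|_{\hat g}^2\le1+z^2$. Along a minimising optical geodesic normal to $\Sigma$, with arc length $s$, we thus have $z\le\sinh s$. Let $\jmath^2$ be the optical area density along it. The Riccati inequality and \eqref{system} give $z\ddot\jmath\le\jmath\ddot z$, whence
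\[
\frac d{ds}\frac\jmath z\le-\frac1{z^2}\le-\frac1{\sinh^2s}.
\]
As $\jmath/z=s^{-1}+o(1)$, it follows that $\jmath\le\cosh s$. The points within optical distance $s\le1$ of $\Sigma$ which have a nearest boundary point in a set $E$ therefore fill an optical volume of at most $Cs|E|_h$.

Let $s=\Lambda\ell$, with $\Lambda$ a large universal constant and $\Lambda\ell_0\le1/10$, and consider the compact set $\mathcal O=\{\hat d(\cdot,\Gamma)\le s\}$. Suppose that $p\in\mathcal O$ has $\hat d(p,\Sigma)\ge s/10$. By \eqref{depth} and Lemma~\ref{Linj}, a $g$-ball of small universal radius around $p$ has optical volume at least $s^3/C$, and lies within optical distance $2s$ of $\Gamma$. By Lemma~\ref{Ldelay} the nearest boundary points of this ball lie within $h$-distance $4s$ of $\Gamma$, in a set of area at most $C\ell s$. Thus $s^3\le C\ell s^2$, which is false for large $\Lambda$. So all of $\mathcal O$ lies within distance $s/10$ of $\Sigma$.

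Let $y$ be the signed $h$-distance from $\Gamma$ on $\{|y|\le2s\}\subset\Sigma$. By Lemma~\ref{Ldelay} it is $1$-Lipschitz for $\hat d$, and we extend it to a $1$-Lipschitz function on $\bar M$. A point with $\hat d(\cdot,\Gamma)=s$ is within $s/10$ of a boundary point at which $9s/10\le|y|\le11s/10$, and hence has $|y|\ge4s/5$. A regular level set near zero of a smoothing of $y$ therefore meets $\mathcal O$ in a compact oriented surface, whose boundary is a curve in $\Sigma$ parallel to $\Gamma$.
\end{proof}

\section{Ground states with degenerate horizons?}\label{sOpen}

The ends in Theorem~\ref{Tends} have the limiting geometry of the degenerate horizon of the critical Kottler metric,
\[
g=\frac{dr^2}{V^2}+r^2h,\qquad V^2=r^2-1+\frac2{3\sqrt3\,r},\qquad K=-1 .
\]
By \eqref{genera}, our construction does not produce this metric when $\Sigma$ has a short non-separating geodesic. We do not know whether it does so for other surfaces. It is the short geodesics which allow the horizon to be removed in Section~\ref{sEnds}, and this suggests the following:

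\begin{Conjecture}
If all closed geodesics of the hyperbolic surface $(\Sigma,h)$ are sufficiently long, then the ground state is the critical Kottler metric, so that $m_0(h)=-\frac4{3\sqrt3}|\Sigma|_h$.
\end{Conjecture}

The uniqueness conjectured in~\cite{CDW} also remains open. It can at best hold up to symmetries of the boundary, since a square torus is filled by the Horowitz-Myers metric of least mass in two ways.

\appendix

\section{A volume comparison}

The following is the estimate of Petersen and Wei~\cite{PW}, in the form used above. A set is star-shaped with respect to $p$ if it is a union of minimising segments starting at $p$.

\begin{Lemma}\label{Lvol}
In a closed three-manifold with a $C^2$ metric, let $E\subset\Ball(p,r)$ be measurable and star-shaped with respect to $p$. Then for $0<s\le r$, with a universal constant $C$,
\[
|E|\le8\,\frac{r^3}{s^3}\,|\Ball(p,s)|+Cr^4\int_E|\Ric|^2 .
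\]
\end{Lemma}

\begin{proof}
Consider a minimising segment of length $l$ in $E$, with volume density $\mathcal J(t)$, and set $\varphi=(\mathcal J'/\mathcal J-2/t)_+$. The Riccati inequality $\varphi'+\frac12\varphi^2+2\varphi/t\le|\Ric|$ implies
\[
(\varphi^3\mathcal J)'\le\big(3|\Ric|\varphi^2-\tfrac12\varphi^4\big)\mathcal J,
\qquad\text{hence}\qquad
\int_0^l\varphi^4\mathcal J\le36\int_0^l|\Ric|^2\mathcal J .
\]
The derivative of $(\mathcal J/t^2)^{1/4}$ is at most $\frac14\varphi\mathcal J^{1/4}t^{-1/2}$. By H\"older's inequality, for $t'\le t\le l$,
\[
\frac{\mathcal J(t)}{t^2}\le8\,\frac{\mathcal J(t')}{t'^2}+Ct\int_0^l|\Ric|^2\mathcal J .
\]
Put $t'=ts/r$, multiply by $t^2$, and integrate over $t$ and over the directions at $p$.
\end{proof}

\end{document}
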